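\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\title{Hilbert transforms along Lipschitz direction fields:\\ Beyond the lacunary model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\T{\mathcal{T}}
\def\HH{\mathcal{H}}
\def\dist{\operatorname{dist}}
\def\beq{\begin{equation}}
\def\endeq{\end{equation}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\maketitle

\begin{abstract}
We show that the truncated Hilbert transform along a Lipschitz direction field is bounded in $L^p(\R^2)$ for $p_0<p<\infty$, where $p_0<2$ is an absolute constant. No lacunarity is assumed. Previously only the exponent $p=2$ was known. We also show that the associated maximal operator is of weak type $(2,2)$, which is Zygmund's conjecture.
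\end{abstract}

\section{Introduction}

A Borel function $u:\R^2\to\R$ determines the field of directions $(1,u)$. The Hilbert transform and the maximal operator along this field are
\beq
H_uf(x,y)=p.v.\int_{-1}^1 f(x-t,y-u(x,y)t)\,\frac{dt}t,
\endeq
\beq
M_uf(x,y)=\sup_{0<r<1}\frac1{2r}\int_{-r}^r|f(x-t,y-u(x,y)t)|\,dt .
\endeq
Conjectures of Stein and of Zygmund, respectively, ask for weak type $(2,2)$ bounds for these operators when $u$ is Lipschitz. See \cite{LL2} and the survey \cite{DP2} for their history.

Guo and Thiele \cite{GT} introduced a lacunary model of the problem. They round a $1$-Lipschitz function with values in $(0,1]$ down to a power of two, and prove that the Hilbert transform along the rounded field is bounded in $L^p$ for $1<p<\infty$. Di Plinio and Parissis \cite{DP1} extended this to lacunary sets of finite order. The first bound valid for all Lipschitz fields, without rounding, is recent.

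\begin{thm}[\cite{OAI}]\label{oai}
There is an absolute $a>0$ such that the Hilbert transform along a $1$-Lipschitz unit vector field, truncated to $|t|<a$, is bounded in $L^2(\R^2)$ with an absolute constant.
\end{thm}

To our knowledge no other exponent has been reached, and Zygmund's conjecture has remained open. We remove the rounding from the theorem of Guo and Thiele in a range of exponents that contains $[2,\infty)$. Regularity is needed only in the second variable:
\beq\label{lip}
|u(x,y)-u(x,y')|\le |y-y'|\qquad\text{for all }x,y,y'.
\endeq

\begin{thm}\label{main}
There is an absolute constant $p_0<2$ with the following property. If $u$ satisfies \eqref{lip} and $p_0<p<\infty$, then for all Schwartz functions $f$
\beq\label{mainbound}
\|H_uf\|_p\le C_p\|f\|_p ,
\endeq
where $C_p$ depends only on $p$.
\end{thm}

The proof does not use Theorem \ref{oai}. It does use the following result.

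\begin{thm}\label{zyg}
If $u$ satisfies \eqref{lip}, then for all $f\in L^2(\R^2)$ and $\lambda>0$
\beq
|\{M_uf>\lambda\}|\le C\lambda^{-2}\|f\|_2^2
\endeq
with an absolute constant $C$.
\end{thm}

Consequently $M_u$ is bounded in $L^p$ for $2<p\le\infty$, and the averages of a locally square integrable function along the field converge to the function almost everywhere. Localizing to small squares and rotating, as in \cite[Section 1]{OAI}, transfers both theorems to Lipschitz unit vector fields with the usual short truncation.

Earlier results away from $p=2$ require more structure. Real analytic fields were treated by Bourgain \cite{Bo} for $M_u$ and by Stein and Street \cite{SS} for $H_u$. For fields independent of $y$, Bateman and Thiele \cite{BT} proved \eqref{mainbound} when $p>3/2$. Theorem \ref{zyg} appears to be new even for such fields. One would like \eqref{mainbound} for all $1<p<\infty$, as in the lacunary model, and we fall short of this. Our $p_0$ is very close to $2$, and the range $p\le3/2$ is open even for fields independent of $y$. We also do not decide whether $M_u$ is of strong type $(2,2)$.

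The proof of Theorem \ref{zyg} is a positive $TT^*$ argument. One step, Lemma \ref{cross}, adapts the covering argument of Lacey and Li \cite{LL2} for rectangles in which one direction is popular. The new point is to dispense with popularity. The proof of Theorem \ref{main} shares its outline with \cite{OAI}: one reduces to a single frequency band by \cite{DGTZ}, discards unpopular directions, limits the remaining directions by the Lipschitz condition along lines, and gains from oscillation along these lines. The gain in \cite{OAI} is a power of a logarithm. We obtain a power, by a dichotomy between deep binary trees of directions and repeated large deviations. The tile analysis goes back to \cite{F}, \cite{LT} and \cite{LL1}, and binary trees of directions were used to measure lacunarity in \cite{Ba}.\\

We end with a normalization and some notation. For $|t|<1$ the map $y\mapsto y-u(x,y)t$ shrinks distances at most by the factor $1-|t|$. Hence
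\beq\label{single}
\|f(x-t,y-u(x,y)t)\|_p\le(1-|t|)^{-1/p}\|f\|_p .
\endeq
For $p>1$ and fixed $c>0$ we may therefore ignore the range $c\le|t|\le1$ in $H_u$ and the radii $r\ge c$ in $M_u$. After a dilation in $x$ we assume from now on
\beq\label{smalllip}
|u(x,y)-u(x,y')|\le10^{-3}|y-y'| .
\endeq
By truncating $u$ and using Fatou's lemma we assume $u$ bounded. Dilations in $y$ replace $u$ by $u(x,wy)/w$ and preserve \eqref{smalllip}.

Lines are regarded as affine functions. For $z=(x,y)$ let $\ell_z$ be the line through $z$ with slope $u(z)$. For a line $\ell$ with slope $a$ put
$$\rho_\ell(t)=|u(t,\ell(t))-a| .$$
We write $P_I$ for normalized Lebesgue measure on an interval $I$, $M_2$ for the Hardy--Littlewood maximal operator in $y$, and $\langle t\rangle=1+|t|$. We fix three shifted dyadic grids such that every interval lies in an interval of comparable length from one of them.

\section{The maximal operator: Proof of Theorem \ref{zyg}}

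Fix one of the three grids. It suffices to estimate the supremum of the averages $|I|^{-1}\int_If(t,\ell_z(t))\,dt$ over the dyadic intervals $I\ni x$ with $|I|\le1$. By monotone convergence we may bound $|I|$ from below. By \eqref{single} and density we may then take $f\ge0$ continuous with compact support.

Let $E$ be a set of finite measure on which the supremum exceeds $2\lambda$, and choose a corresponding interval $I(z)$ measurably for $z\in E$. By uniform continuity and a dilation in $y$, we may assume that $f$ has average at least $\lambda$ over
$$R(z)=\{(t,\tilde y):t\in I(z),\ |\tilde y-\ell_z(t)|\le1\}.$$
By Cauchy--Schwarz it is enough to find $E'\subset E$ with $|E'|\ge|E|/2$ and
\beq\label{ttstar}
\int_{E'}\int_{E'}\frac{|R(z)\cap R(z')|}{|R(z)||R(z')|}\,dz\,dz'\lesssim|E| .
\endeq
We abbreviate $I=I(z)$, $I'=I(z')$ and $\rho_z=\rho_{\ell_z}$.

To construct $E'$ we first define sets $G_j(z)\subset I$ for $j\ge0$. Let $G_j(z)$ be the union of
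\beq\label{quantile}
\{t\in I:P_I(\rho_z\le\rho_z(t))\le2^{-j}\}
\endeq
and of all sets $\{t\in J:\rho_z(t)\le2^{k-5}\}$, where $k\in\Z$ and the dyadic interval $J\subset I$ satisfy
\beq\label{gap}
P_J(\rho_z\le2^{k-5})\le4^{-j},\qquad P_J(\rho_z\le2^{k+4})>2^{-j}.
\endeq
Then $G_0(z)=I$, and
\beq\label{Gsmall}
|G_j(z)|\lesssim2^{-j}|I| .
\endeq
Indeed, the set \eqref{quantile} has measure at most $2^{-j}|I|$. For $j\ge1$ and fixed $k$, the maximal intervals satisfying \eqref{gap} have total length at most $2^{j+1}|\{t\in I:2^{k-5}<\rho_z(t)\le2^{k+4}\}|$. Multiply by $4^{-j}$ and sum over $k$.

For $t\in\R$ define a measure on the real line by
$$\mu_j^t(Y)=\int_E1_{G_j(z)}(t)\,1_Y(\ell_z(t))\,\frac{dz}{|I(z)|}.$$
By \eqref{Gsmall} we have $\int\mu_j^t(\R)\,dt\lesssim2^{-j}|E|$. Put $\varepsilon_j=(j+1)^22^{-j}$, and let $E'$ consist of the points $(x,y)\in E$ with
\beq\label{retained}
\mu_j^x([y-r,y+r])\le C\varepsilon_jr\qquad\text{for all }j\ge0,\ r>0 .
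\endeq
The weak type $(1,1)$ maximal inequality on vertical lines gives $|E'|\ge|E|/2$ if $C$ is a large absolute constant.

By symmetry we need only consider pairs $z,z'\in E'$ with $I'\subset I$ and $R(z)\cap R(z')\ne\emptyset$. We call such $z$ a long partner of $z'$, and $z'$ a short partner of $z$. The weight of a set of pairs is its contribution to \eqref{ttstar}. With $\theta=|u(z)-u(z')|$, the integrand is
$$\lesssim\frac1{|I|\max(1,\theta|I'|)},$$
and $|\ell_z-\ell_{z'}|\le2$ at some point of $I'$. If $\theta|I'|<2$, then $|\ell_z(x')-y'|\le4$. By \eqref{retained} with $j=0$, such long partners of a fixed $z'$ have weight $O(1)$.

Every other pair has a \emph{class} $n$, defined by $2^n\le\theta<2^{n+1}$. Here $2^n|I'|>1$ and $|\ell_z(x')-y'|\le2^{n+2}|I'|$. Thus \eqref{retained} gives for fixed $z'$, $n$ and $j$:
\beq\label{oneclass}
\text{the long partners of class $n$ with $x'\in G_j(z)$ have weight }O(\varepsilon_j).
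\endeq
Also $|\ell_z-\ell_{z'}|\le2\theta$ on $I$. By \eqref{smalllip} we obtain on $I$
\beq\label{compare}
|\rho_z-\rho_{z'}|\le3\cdot2^n,\qquad
\{\rho_{z'}\le2^{n-4}\}\subset S_n:=\{2^{n-1}\le\rho_z<2^{n+2}\}.
\endeq
Each point of $I$ lies in at most three of the sets $S_n$. Put
$$B(z',n)=\{t\in I':\rho_{z'}(t)\le2^{n-4}\},$$
and note that $x'\in B(z',n)$. The \emph{level} $j(z',n)\in\{0,1,\dots,\infty\}$ is the largest $j$ with $|B(z',n)|\le16^{-j}|I'|$. It is nonincreasing in $n$.

\begin{lem}\label{cross}
Fix $z$, $n$ and $j<\infty$. Let $\mathcal G$ be a measurable set of short partners of $z$ of class $n$ and level at least $j$, and let $U$ be the union of their intervals. Then $\mathcal G$ has weight $O(\varepsilon_{4j}|U|/|I|)$.
\end{lem}

\begin{proof}
Splitting $\mathcal G$ into $O(1)$ parts, assume that $u$ varies by at most $2^{n-5}$ on $\mathcal G$. For $z'\in\mathcal G$ choose $t(z')\in I'$ at which $|\ell_z-\ell_{z'}|\le2$. Let $\mathcal J$ be the family of dyadic intervals that contain $I(z'')$ for some $z''\in\mathcal G$.

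Fix $J\in\mathcal J$ and such a point $z''$. If $z'\in\mathcal G$ and $t(z')\in J\subset I'$, then comparing both lines with $\ell_z$ gives $|\ell_{z'}(x'')-y''|\le2^{n+3}|J|$. Therefore
$$\rho_{z'}(x'')\le10^{-3}2^{n+3}+2^{n-5}\le2^{n-4}.$$
By the assumption on the level and \eqref{quantile}, we have $x''\in G_{4j}(z')$. Now \eqref{retained} at the point $z''$ yields
\beq\label{box}
\int_{\{z'\in\mathcal G:\ t(z')\in J\subset I'\}}\frac{dz'}{2^n|I'|}\lesssim\varepsilon_{4j}|J| .
\endeq
For $z'\in\mathcal G$ let $J$ be the smallest member of $\mathcal J$ containing $t(z')$, and let $J^\circ$ be the half of $J$ containing $t(z')$. Then $J\subset I'\subset U$. The intervals $J^\circ$ are maximal among the dyadic intervals not in $\mathcal J$, so they are disjoint. Summing \eqref{box} over them proves the lemma.
\end{proof}

Letting $j\to\infty$ in the lemma shows that pairs of infinite level have weight zero. Call a pair of class $n$ and finite level $j$ \emph{regular} if one of the following holds:
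\begin{enumerate}
\item[(a)] $P_J(S_n)>4^{-j}$ for some dyadic $J$ with $I'\subset J\subset I$;
\item[(b)] $B(z',n)\subset G_j(z)$.
\end{enumerate}
Fix $z$ and $j$, and let $U_n$ be the union of the intervals $I'$ of the regular short partners of class $n$ and level $j$. In case (b) the set $S_n\cap G_j(z)$ has density more than $16^{-j-1}$ in $I'$. Passing to maximal dyadic intervals, we get
$$\sum_n|U_n|\le\sum_n\big(4^j|S_n|+16^{j+1}|S_n\cap G_j(z)|\big)\lesssim8^j|I| .$$
By Lemma \ref{cross}, the regular short partners of $z$ have weight $\lesssim\sum_j8^j\varepsilon_{4j}\lesssim1$.

For the irregular pairs we fix $z'$ instead.

\begin{lem}\label{nested}
Suppose that $z'$ has an irregular long partner $z_1$ of class $k$ and level $j$. If $z$ is a long partner of $z'$ of class $n\le k-10$, then $B(z',n)\subset G_j(z)$.
\end{lem}

\begin{proof}
Let $I_1=I(z_1)$. Since (a) fails for $z_1$, \eqref{compare} gives
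\beq\label{link1}
P_J(\rho_{z'}\le2^{k-4})\le4^{-j}\qquad\text{for all dyadic }J\text{ with }I'\subset J\subset I_1 .
\endeq
Since (b) fails, some point of $B(z',k)$ lies outside the set \eqref{quantile} formed with $z_1$. Thus $P_{I_1}(\rho_{z_1}<2^{k+2})>2^{-j}$, and by \eqref{compare}
\beq\label{link2}
P_{I_1}(\rho_{z'}\le2^{k+3})>2^{-j}.
\endeq
On $I$ we have $|\rho_z-\rho_{z'}|\le2^{k-8}$, and on $B(z',n)$ we have $\rho_z\le2^{k-5}$. Let $J$ be the shorter of $I$ and $I_1$. By \eqref{link1}, $P_J(\rho_z\le2^{k-5})\le4^{-j}$. If $J=I$, then $B(z',n)$ lies in the set \eqref{quantile}. If $J=I_1$, then \eqref{link2} shows that \eqref{gap} holds. In both cases $B(z',n)\subset G_j(z)$.
\end{proof}

List the classes of the irregular long partners of $z'$ that lie in a fixed residue class modulo $10$ as $n_0>n_1>\cdots$. Put $j_i=j(z',n_i)$, so that $j_{i-1}\le j_i$. By Lemma \ref{nested}, each long partner of class $n_i$ with $i\ge1$ satisfies $B(z',n_i)\subset G_{j_{i-1}}(z)$. One of these partners is irregular, so $j_{i-1}<j_i$. By \eqref{oneclass}, the listed classes have total weight
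$$\lesssim\varepsilon_0+\sum_{i\ge1}\varepsilon_{j_{i-1}}\lesssim1 .$$
This proves \eqref{ttstar} and Theorem \ref{zyg}.

\section{Proof of Theorem \ref{main}: Initial reductions}

We write $*_2$ for convolution in $y$. The following result reduces the problem to one frequency band.

\begin{thm}[{\cite[Corollary 1.4]{DGTZ}}]\label{dgtz}
Let $|u|\le1$, and let each $u(x,\cdot)$ have Lipschitz constant at most $1/100$. Let $\beta\neq0$ be a real even Schwartz function with $\widehat\beta$ supported in $\pm[1,101/100]$, and put $\beta_w=w^{-1}\beta(\cdot/w)$. If $1<q<2$ and $\|H_u(\beta_w*_2f)\|_q\lesssim\|f\|_q$ uniformly in $w>0$, then
$$\|H_uf\|_p\lesssim\|f\|_p\qquad\text{for}\quad1+\frac1{3-q}<p<\infty .$$
\end{thm}

Note that $1+1/(3-q)<2$. By dilation in $y$ it suffices to verify the hypothesis for $w=1$ and some $q<2$, uniformly over all bounded $u$ satisfying \eqref{smalllip}. We normalize $\|\beta\|_1,\|\beta'\|_1\le1$.

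Choose a smooth odd function $\psi$ supported in $0<|t|\le1/4$ with $\sum_{L\in2^\Z}\psi(t/L)/L=1/t$, and define
$$T_Lf(z)=\int(\beta*_2f)(x-t,y-u(z)t)\,\psi(t/L)\,\frac{dt}L,\qquad T=\sum_LT_L .$$
The sum runs over the \emph{scales}, by which we mean the powers of two in $[L_{\min},L_0]$. Here $L_0$ is a small absolute constant, and no estimate will depend on $L_{\min}>0$. By \eqref{single} it is enough to bound $T$. Marcinkiewicz interpolation reduces this to the next proposition.

\begin{prop}\label{restricted}
There is $\epsilon>0$ with the following property. Let $F,G$ have finite positive measure, let $\kappa=|F|/|G|$, and let $|f|\le1_F$. Then
\beq\label{easy}
\int_G|Tf|\lesssim\kappa^{1/2-5\epsilon}|G|
\endeq
and
\beq\label{hard}
\int_G|Tf|\lesssim\kappa^{1/2+5\epsilon}|G| .
\endeq
\end{prop}

We assume $\epsilon\le10^{-4}$ and fix its value at the end of Section \ref{sec4}. Implicit constants in the present section may depend on $\epsilon$.

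A \emph{tile} $s$ consists of an interval $I_s$, whose length is a power of two in $[L_{\min},1]$, and a line $\ell_s$ with slope $a_s$. It \emph{passes through} $z$ if $x\in I_s$ and $\ell_s(x)=y$. A \emph{bump} on $I$ is a smooth function $\alpha$ supported in the middle half $\frac12I$ with $|\alpha^{(k)}|\le|I|^{-k}$ for $0\le k\le2/\epsilon$. Put
$$[f]_s=\sup\frac1{|I_s|}\Big|\int\alpha(t)\,(\tilde\beta*_2f)(t,\ell_s(t))\,dt\Big|,$$
where $\alpha$ runs over the bumps on $I_s$ and $\tilde\beta\in\{\beta,\beta'\}$. Thus $[f]_s\le1$. Two tiles are \emph{$K$-close} if $|\ell_s-\ell_{s'}|\le K^3$ at some point of $I_s\cap I_{s'}$ and
$$|a_s-a_{s'}|\le K^3/\min(|I_s|,|I_{s'}|).$$

\begin{lem}\label{select}
Let $K\ge K_0(\epsilon)$ and $\sigma\ge K^{-1/\epsilon}$, and let $\mathcal C$ be a set of tiles with $[f]_s>\sigma$. There is a finite set $\A\subset\mathcal C$, no two members of which are $K$-close, such that each tile of $\mathcal C$ is $K$-close to a member of $\A$ whose interval is at least as long. For $s\in\A$ there is a function
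$$\varphi_s(x,y)=\alpha_s(x)\tilde\beta_s(\ell_s(x)-y),\qquad\tilde\beta_s\in\{\beta,\beta'\},$$
with $\operatorname{Re}\int f\varphi_s\ge\sigma|I_s|/2$, with Fourier support in
\beq\label{supp}
\{(\xi,\eta):1\le|\eta|\le2,\ |\xi+a_s\eta|\le K/|I_s|\},
\endeq
and such that for every $m$, with $C_m$ independent of $\epsilon$,
\beq\label{decay}
|\alpha_s(x)|\le C_m\big\langle K\dist(x,\tfrac12I_s)/|I_s|\big\rangle^{-m}.
\endeq
Moreover,
\beq\label{bessel}
\Big\|\sum_{s\in\A}\varphi_s\Big\|_2^2\lesssim K^2\sum_{s\in\A}|I_s|,\qquad
\sum_{s\in\A}|I_s|\lesssim K^2\sigma^{-2}|F| .
\endeq
\end{lem}

\begin{proof}
Select tiles greedily in order of nonincreasing length. The second bound in \eqref{bessel}, applied at each finite stage, will show that the selection stops.

Take a bump witnessing $[f]_s>\sigma$ and multiply it by a suitable unimodular constant. Obtain $\alpha_s$ by restricting it smoothly to the frequencies $|\xi|\le K/|I_s|$. This changes the bump by $O(K^{-1-1/\epsilon}|I_s|)$ in $L^1$, and gives the stated properties of $\varphi_s$.

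Fix $s$ with center $c_s$, and let $|I_{s'}|\le|I_s|$. By \eqref{supp}, $\varphi_s$ and $\varphi_{s'}$ are orthogonal unless $|a_s-a_{s'}|\le2K/|I_{s'}|$. In that case let $k$ be the integer part of $\ell_s-\ell_{s'}$ at the center of $I_{s'}$. Integrating first in $y$ gives
$$\Big|\int\varphi_s\overline{\varphi_{s'}}\Big|\lesssim\int|\alpha_s\alpha_{s'}|\langle\ell_s-\ell_{s'}\rangle^{-2}\lesssim K^2\langle k\rangle^{-2}\int_{I_{s'}}\Big\langle\frac{t-c_s}{|I_s|}\Big\rangle^{-2}dt .$$
Selected tiles $s'$ with the same $k$ have disjoint intervals, since otherwise they would be $K$-close. Summation gives the first bound in \eqref{bessel}. The second follows by pairing $\sum\varphi_s$ with $f$.
\end{proof}

The \emph{tree} $\T(s,K)$ is the set of pairs $(z,L)$ of a point and a scale with
$$x\in3I_s,\qquad L\le|I_s|,\qquad|y-\ell_s(x)|\le K,\qquad L|u(z)-a_s|\le K .$$
If a tree contains $(z,L)$, it contains $(z,L')$ for all scales $L'\le L$. In the next lemma $C_0$ is a large absolute constant, and we require $C_0L_0\le1$.

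\begin{lem}\label{tree}
Let $K\ge2$. For each $z$ in a set $Z$ let $\mathcal L(z)$ be a set of consecutive scales, depending measurably on $z$, with $(z,L)\in\T(s,K)$ for $L\in\mathcal L(z)$. Assume that $[f]_{s'}\le\sigma$ whenever $s'$ passes through some $z\in Z$ and, for some $L\in\mathcal L(z)$,
$$L\le|I_{s'}|\le C_0|I_s|,\qquad L|a_{s'}-u(z)|\le1,\qquad|I_{s'}||a_{s'}-a_s|\le K .$$
Then
$$\int_Z\Big|\sum_{L\in\mathcal L(z)}T_Lf(z)\Big|\,dz\lesssim\sigma K|I_s|^{1/4}|Z|^{3/4}.$$
\end{lem}

\begin{proof}
We bound the $L^4$ norm of the sum by $O(\sigma K|I_s|^{1/4})$. It is supported in a set of measure $O(K|I_s|)$, and each term is $O(\sigma)$. So we may discard the $O(\log K)$ scales with $L|u(z)-a_s|>1$. In each remaining term we replace $u(z)$ by $a_s$. Differentiating in the slope and using the hypothesis for $\beta'$, we see that this costs $O(\sigma L|u(z)-a_s|)$, which sums to $O(\sigma)$.

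Fix $|h|\le K$ and put $\phi(t)=(\beta*_2f)(t,\ell_s(t)+h)$. Let $X$ be the set of $x$ such that $(x,\ell_s(x)+h)\in Z$ has a remaining scale, and let $L(x)$ be the smallest one. Define
$$d(t)=\inf_{x\in X}(L(x)+|t-x|).$$
Take a smooth Whitney partition of unity $\{\chi_J\}$, with boundedly overlapping supporting intervals $J$, such that $|J|\sim\int\chi_J\sim d$ on $J$. Keep the $J$ that meet $\{d\le2\min(|I_s|,L_0)\}$. Their total length is $O(|I_s|)$.

A function supported in such a $J$, with $k$-th derivative $O(|J|^{-k})$, is a bounded multiple of a bump on an interval $I'$ that contains some $x\in X$ and has $L(x)\le|I'|\lesssim|J|$. By hypothesis its integral against $\phi$ is $O(\sigma|J|)$. In particular the numbers $c_J=\int\phi\chi_J/\int\chi_J$ are $O(\sigma)$. The function $\tilde\phi=\sum c_J\chi_J$ thus has $L^4$ norm $O(\sigma|I_s|^{1/4})$. Its contribution is controlled by the maximal truncated Hilbert transform.

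Let $x\in X$, and let $L$ be a remaining scale at $x$. If $J$ meets $[x-L/4,x+L/4]$, then $J$ was kept and $|J|+\dist(x,J)\lesssim L$. Since $(\phi-c_J)\chi_J$ has mean zero, we may subtract from the kernel its value at the center of $J$. The contribution of $(\phi-c_J)\chi_J$ at scale $L$ is therefore $O(\sigma|J|^2/L^2)$. Summing over $L$ and $J$ gives
$$O\Big(\sigma\sum_J\frac{|J|^2}{(|J|+\dist(x,J))^2}\Big).$$
By the Fefferman--Stein maximal inequality this has $L^4$ norm $O(\sigma|I_s|^{1/4})$. Integration in $h$ completes the proof.
\end{proof}

We now prove \eqref{easy}. For $n\ge1$ apply Lemma \ref{select} with $\sigma=2^{-n}$ and $K_n=K_02^{\epsilon n}$ to all tiles with $[f]_s>2^{-n}$. Call the resulting family $\A_n$. The \emph{generation} of a pair $(z,L)$ is the least $n$ such that it lies in $\T(s,2K_n^3)$ for some $s\in\A_n$.

If $(z,L)$ lies in none of the trees associated with $\A_n$, then $[f]_{s'}\le2^{-n}$ for all tiles $s'$ through $z$ with $|I_{s'}|\ge L$ and $L|a_{s'}-u(z)|\le1$. So pairs of generation $n$ satisfy the hypothesis of Lemma \ref{tree} with $\sigma=2^{1-n}$, and $T_Lf(z)=0$ for pairs that have no generation. For fixed $z$ the scales of generation $n$ are consecutive. They all lie in one tree, namely any tree that contains the largest of them. We assign $z$ to one such tree, so that different trees receive disjoint sets of points.

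Consider the pairs of generation $n$ with $z\in G$ and $L>L_*(z)$, for any measurable function $L_*\ge0$. Let $Z_n$ be the set of points occurring in them. By Lemma \ref{tree}, H\"older's inequality and \eqref{bessel}, their contribution to $\int_G|Tf|$ is
\beq\label{generation}
\lesssim K_n^42^{-n/2}|F|^{1/4}|Z_n|^{3/4}.
\endeq
Take $L_*=0$. Since $|Z_n|\lesssim\min(|G|,K_n^54^n|F|)$, the last display is
$$\lesssim K_n^8\min(2^{-n/2}\kappa^{1/4},2^n\kappa)|G|\lesssim2^{-2\epsilon n}\kappa^{1/2-5\epsilon}|G| .$$
This proves \eqref{easy}.\\

In proving \eqref{hard} we may assume, by \eqref{easy}, that $\kappa$ is small. Put
\beq\label{param}
\delta=\kappa^{100\epsilon},\qquad\sigma=\kappa^{5/8},\qquad K\sim\kappa^{-1/1000}\ \text{ a power of two}.
\endeq
Call a tile $s$ \emph{popular} if $|I_s|\le L_0$ and the set
$$E(s)=\{z\in G:x\in I_s,\ |y-\ell_s(x)|\le1,\ |I_s||u(z)-a_s|\le1\}$$
has measure at least $\delta|I_s|$. Select greedily, in order of nonincreasing length, popular tiles $R$ with disjoint sets $E(R)$. We call them \emph{tops}. They satisfy
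\beq\label{tops}
\sum_R|I_R|\le|G|/\delta .
\endeq
For each popular $s$ there is a top $R$ with $|I_R|\ge|I_s|$ such that $E(R)$ meets $E(s)$. Then $I_s\subset3I_R$, $|I_s||a_s-a_R|\le2$, and $|\ell_s-\ell_R|\le4$ on $I_s$. Call a pair \emph{dense} if it lies in $\T(R,K)$ for some top $R$, and \emph{sparse} otherwise. The sparse scales of $z$ are those above some $L_*(z)$.

We estimate the sparse pairs first. Let $2^n\le(\kappa\delta)^{-1/2}$, $s\in\A_n$ and $K'=2K_n^3$. Note that $K'\lesssim\kappa^{-3\epsilon}$ is much smaller than $K$. Let $Z$ be the set of $z\in G$ whose smallest sparse scale $L(z)$ satisfies $(z,L(z))\in\T(s,K')$. We claim that
\beq\label{sparse}
|Z|\lesssim K'^2\delta|I_s| .
\endeq
Let $\mathcal J$ consist of the dyadic intervals $J$ for which there is $z\in Z$ with $x\in J$ and $L(z)\le|J|$. For $z'\in Z$ let $J$ be the smallest member of $\mathcal J$ containing $x'$. Then $|J|\le L(z')$. As in the proof of Lemma \ref{cross}, the intervals $J$ so obtained have disjoint halves, and hence total length $O(|I_s|)$. The points $z'$ belonging to a given $J$ are covered by $O(K'^2)$ sets $E(s')$ with $I_{s'}=J$ and $|\ell_{s'}-\ell_s|\lesssim K'$ on $J$. None of these tiles $s'$ is popular, because otherwise the pair $(z,L(z))$ witnessing $J\in\mathcal J$ would be dense. This proves \eqref{sparse}.

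For these $n$ we therefore have $|Z_n|\lesssim K_n^8\delta4^n|F|$ in \eqref{generation}. For larger $n$ we use $|Z_n|\le|G|$. Summing over $n$, the sparse pairs contribute
\beq\label{sparsetotal}
\lesssim\kappa^{-10\epsilon}\delta^{1/4}\kappa^{1/2}|G|=\kappa^{1/2+15\epsilon}|G| .
\endeq

We turn to the dense pairs. Say that a tile $s$ is \emph{subordinate} to a top $R$ if $I_s$ meets $3I_R$ and
$$|I_s|\le C_0|I_R|,\qquad|I_s||a_s-a_R|\le K,\qquad|\ell_s-\ell_R|\le2K\ \text{ on }I_s .$$
Apply Lemma \ref{select}, with the parameters \eqref{param}, to the tiles that are subordinate to some top and have $[f]_s>\sigma$. From now on $\A$ and $\varphi_s$ refer to this application. Put
$$\Omega=\bigcup_{s\in\A}\{z:x\in3I_s,\ |y-\ell_s(x)|\le2K^3\}.$$
Every subordinate tile through a point outside $\Omega$ has $[f]_s\le\sigma$. Assign each $z\in G\setminus\Omega$ to a top whose tree contains all its dense scales. By Lemma \ref{tree} and \eqref{tops}, the dense pairs with $z\in G\setminus\Omega$ contribute
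\beq\label{densetotal}
\lesssim\sigma K\delta^{-1/4}|G|\lesssim\kappa^{3/5}|G| .
\endeq
It remains to show that
\beq\label{omega}
|\Omega|\lesssim\kappa^{1/10}|G| .
\endeq
Indeed, \eqref{easy} then bounds $\int_{G\cap\Omega}|Tf|$ by $O(\kappa^{1/2+1/20-5\epsilon}|G|)$. Together with \eqref{sparsetotal} and \eqref{densetotal} this gives \eqref{hard}.

For each top $R$ choose an interval $J_R$ from one of the three grids that contains $I_R$ and the intervals of all tiles subordinate to $R$, with $|J_R|\lesssim|I_R|$. We take $L_0$ so small that $|J_R|<1$. Define
$$s^*=\{z:x\in I_s,\ |y-\ell_s(x)|\le K^2\},\qquad R^*=\{z:x\in J_R,\ |y-\ell_R(x)|\le2K^2\},$$
and $N=\sum_{s\in\A}1_{s^*}$. Members of $\A$ subordinate to the same top have disjoint intervals, as they are not $K$-close. Hence
\beq\label{count}
\sum_{s\in\A}|I_s|\lesssim|G|/\delta,\qquad N\le\sum_R1_{R^*}.
\endeq
For $z\in E(R)$ we have $|\ell_z-\ell_R|\lesssim1$ on $J_R$, and so
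$$|F\cap R^*|\lesssim K^2|I_R|\,M_uM_21_F(z).$$
Average over $E(R)$, sum over $R$, and apply Theorem \ref{zyg}. This gives
\beq\label{NonF}
\int_FN\lesssim K^2\delta^{-1}\int_GM_uM_21_F\lesssim K^2\delta^{-1}\kappa^{1/2}|G| .
\endeq

The key fact is that the functions $\varphi_s$ nearly exhibit square root cancellation.

\begin{prop}\label{key}
If $\epsilon$ is a sufficiently small absolute constant and $\kappa$ is small, then outside a set of measure $O(\kappa^3|G|)$
$$\Big|\sum_{s\in\A}\varphi_s\Big|\lesssim\kappa^{-1/100}(N+1)^{1/2}.$$
\end{prop}

Assume this for the moment. Use Cauchy--Schwarz, with \eqref{NonF} off the exceptional set and with \eqref{bessel} and \eqref{count} on it. We obtain
$$\sigma\sum_{s\in\A}|I_s|\lesssim\int_F\Big|\sum_{s\in\A}\varphi_s\Big|\lesssim K\delta^{-1/2}\kappa^{3/4-1/100}|G| .$$
Thus $|\Omega|\lesssim K^4\delta^{-1/2}\kappa^{1/8-1/100}|G|$, which implies \eqref{omega}. Theorem \ref{main} is now reduced to Proposition \ref{key}.

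\section{Proof of Theorem \ref{main}: Main argument}\label{sec4}

In this section implicit constants are independent of $\epsilon$. We will choose a large constant $A$, then a small constant $\vartheta$, and finally $\epsilon$. The number $\kappa$ is small in terms of all of these.

Let $m=20000$, so that $K^{-m}\lesssim\kappa^{20}$. For $s\in\A$ put
$$\chi_s(z)=\big\langle K\dist(x,\tfrac12I_s)/|I_s|\big\rangle^{-m}\big\langle(y-\ell_s(x))/K\big\rangle^{-m}.$$
The integral of $\chi_s$ over the complement of $s^*$ is $O(K^{2-m}|I_s|)$. By \eqref{count}, all points $z$ outside a set of measure $O(\kappa^3|G|)$ satisfy
\beq\label{admissible}
\sum_{s:\,z\notin s^*}\chi_s(z)\le1,\qquad N(z)\le\kappa^{-4}.
\endeq
We consider only such points.

Let $\omega_s$ be the standard dyadic interval of length $K^2/|I_s|$ that contains $a_s$. For a standard dyadic interval $\omega$ of slopes define
$$\Xi_\omega=\sum_{\omega_s\subset\omega}\varphi_s,\qquad N_\omega=\sum_{\omega_s\subset\omega}\chi_s(z)\le N(z)+1 .$$
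Let $\HH=L^2(\R,\langle h/K\rangle^{-2m}dh)$. We measure the size of a function $\Xi$ near $z$ by
$$\Lambda(\Xi;a,r)=\sup_t\langle rt\rangle^{-3m}\|\Xi(x+t,y+at+\cdot)\|_\HH ,$$
and put $\lambda_\omega=\Lambda(\Xi_\omega;c_\omega,|\omega|)$, where $c_\omega$ is the center of $\omega$. If $r\ge|\omega_s|$ and $|a-a_s|\lesssim r$, then \eqref{decay} gives
\beq\label{trivial}
\|\varphi_s(x+t,y+at+\cdot)\|_\HH\lesssim\langle rt\rangle^{2m}\chi_s(z).
\endeq
In particular $\lambda_\omega\lesssim N_\omega$. If $\dist(a,\omega)\lesssim|\omega|$, then
\beq\label{slope}
\Lambda(\Xi_\omega;a,|\omega|)+N_\omega^{1/2}\sim\lambda_\omega+N_\omega^{1/2}.
\endeq
Indeed, for $|\omega||t|\le K$ the change of slope is a vertical shift by $O(K)$, which changes the norm in $\HH$ by a bounded factor. By \eqref{trivial} and \eqref{admissible}, the other $t$ contribute $O(K^{-m}N_\omega)=O(N_\omega^{1/2})$.

For $i\ge1$ call $\omega$ \emph{$i$-high} if $\lambda_\omega^2\ge A^{2i}N_\omega>0$. For large $A$ such an interval has $N_\omega>1$. By \eqref{admissible} it then contains some $\omega_s$ with $z\in s^*$.

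Let $n$ be the largest integer with $A^{4n+2}\le\kappa^{-1/50}$. For small $\kappa$,
\beq\label{nlarge}
A^{5n}\ge\kappa^{-1/50}.
\endeq
The vertical frequencies of $\Xi_\omega$ are at most $2$, so $|\Xi_\omega(z)|\lesssim\lambda_\omega$. Also $\sum_\A\varphi_s$ is a sum of two functions $\Xi_\omega$. It therefore suffices to show that the points $z$ possessing a $(2n+1)$-high interval form a set of measure $O(\kappa^3|G|)$.

Given an $(i+1)$-high interval $\omega$, let $\omega'$ be a shortest $i$-high interval in $\omega$. If there is an $i$-high $\omega''\subset\omega$ with
$$\dist(\omega',\omega'')\ge1000|\omega''|,$$
we say that this step \emph{branches} and give $\omega$ the two successors $\omega'$ and $\omega''$. Otherwise $\omega'$ is the only successor. Start from a $(2n+1)$-high interval and perform $2n$ steps. Then at least one of the following holds at $z$.
\begin{enumerate}
\item[(I)] Some path has $n$ steps that do not branch.
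\item[(II)] There are $1$-high intervals $\omega_v$, indexed by the binary words $v$ of length at most $n$, such that $\omega_{v0},\omega_{v1}\subset\omega_v$ and
$$\dist(\omega_{v0},\omega_{v1})\ge1000\max(|\omega_{v0}|,|\omega_{v1}|).$$
\end{enumerate}

We exclude (I) with a one-dimensional large deviation estimate. It is an iterated good-$\lambda$ inequality in the spirit of \cite{CWW}. Let $f_j:\R\to\HH$, $j\ge j_0$, be Schwartz functions, all but finitely many zero, with Fourier support in $2^j\le|\xi|\le10^42^j$. Put
$$f_j^*(x)=\sup_t\langle2^jt\rangle^{-3m}\|f_j(x+t)\|,\qquad\Phi_j=\sum_{j'\le j}f_{j'}.$$
Each $f_j^*$ is constant up to a bounded factor on intervals of length $O(2^{-j})$. Writing $f_j'$ as a convolution gives $\|f_j'\|\lesssim2^jf_j^*$. Summing a geometric series, we get
\beq\label{slow}
\|\Phi_j(x+t)-\Phi_j(x)\|\lesssim\langle2^jt\rangle^{3m}\max_{j'\le j}f_{j'}^*(x).
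\endeq

\begin{lem}\label{deviation}
Let $2\le q<\infty$, and let $B$ exceed a large absolute constant. Let $V_1,\dots,V_k>0$ satisfy $V_{i+1}\ge100V_i$, and let $I$ be an interval with $|I|\ge2^{-j_0}$. Let $Z$ be the set of $x\in I$ such that for each $i\le k$ there is $j$ with
\beq\label{event}
\sum_{j'\le j}f_{j'}^*(x)^2\le V_i,\qquad\|\Phi_j(x)\|\ge B\sqrt{V_i}.
\endeq
Then $|Z|\le3(C_qB^{-q})^{k-1}|I|$.
\end{lem}

\begin{proof}
For $x\in Z$ let $j_i(x)$ be the least $j$ with $\|\Phi_j(x)\|\ge B\sqrt{V_i}$. It satisfies \eqref{event}, and $\|\Phi_j(x)\|\le(B+1)\sqrt{V_i}$ for $j\le j_i(x)$. Let $J_i(x)$ be the dyadic interval of length $2^{-j_i(x)}$ containing $x$, and put $U_i=\bigcup_{x\in Z}J_i(x)$. Then $Z\subset U_k\subset\dots\subset U_1\subset3I$. It suffices to show that
$$|U_{i+1}\cap J|\le C_qB^{-q}|J|$$
for each maximal interval $J$ among the $J_i(x)$.

Let $|J|=2^{-j_*}$. By \eqref{slow} we have $\|\Phi_j\|\le(B+C)\sqrt{V_i}$ on $J$ for $j\le j_*$. So if $x\in Z\cap J$, then $j_{i+1}(x)>j_*$. By \eqref{slow} again,
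\beq\label{jump}
\|\Phi_{j_{i+1}(x)}-\Phi_{j_*}\|\ge\tfrac12B\sqrt{V_{i+1}}\qquad\text{on }J_{i+1}(x).
\endeq

Let $g_j$ be the primitive of $f_j$ with the same Fourier support, so that $\|g_j\|\lesssim2^{-j}f_j^*$. Take a smooth partition of unity $\zeta_Q$ indexed by the dyadic intervals $Q$ of length $2^{-j}$, with $\zeta_Q$ supported in $3Q$. The function $b_Q=(g_j\zeta_Q)'$ has mean zero, is supported in $3Q$, and satisfies
$$\|b_Q\|+|Q|\|b_Q'\|\lesssim c_Q:=\inf_Qf_j^* .$$
Let $\mathcal Q$ consist of the $Q$ of length $2^{-j}$ such that, for some $x\in Z\cap J$, we have $j_*<j\le j_{i+1}(x)$ and $3Q$ meets $J_{i+1}(x)$. Then
$$\sum_{Q\in\mathcal Q}c_Q^21_Q\lesssim V_{i+1}1_{3J}.$$
To see this at a given point, take the smallest $Q\in\mathcal Q$ containing it and use \eqref{event} at the associated $x$.

On $J_{i+1}(x)$ the difference in \eqref{jump} equals the sum of the $b_Q$ with $Q\in\mathcal Q$ and $|Q|\ge2^{-j_{i+1}(x)}$. The standard Littlewood--Paley inequality for Hilbert space valued smooth atoms, with Cotlar's inequality for the truncations, gives
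$$\Big\|\sup_r\Big\|\sum_{Q\in\mathcal Q,\,|Q|\ge r}b_Q\Big\|_\HH\Big\|_q\le C_q\Big\|\Big(\sum_{Q\in\mathcal Q}c_Q^21_Q\Big)^{1/2}\Big\|_q .$$
Chebyshev's inequality and \eqref{jump} finish the proof.
\end{proof}

Suppose that (I) holds at $z$. The last interval of the path contains some $\omega_s$ with $z\in s^*$. Put $a=a_s$ and $h=y-\ell_s(x)$, so that $|h|\le K^2$. Let $\mathcal W$ consist of those maximal dyadic intervals $\nu$ with $\dist(a,\nu)\ge1001|\nu|$ that have length at least $|\omega_s|$. On either side of $a$ these intervals grow with the distance from $a$, and there are $O(1)$ of each length. For a given side define
$$f_j(t)=\sum_{\nu}\Xi_\nu(t,\ell_s(t)+h+\cdot),$$
where the sum runs over the $\nu\in\mathcal W$ of length $2^j$ on that side. These functions depend only on $s$, $h$ and the side. By \eqref{supp} they have the Fourier support required above, with $2^{j_0}=|\omega_s|$.

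Consider a step of the path that does not branch, from an $(i+1)$-high $\omega$ to $\omega'$. Put $V=A^{2i}N_\omega\ge1$, so that $\lambda_\omega\ge A\sqrt V$. No $\nu\in\mathcal W$ contained in $\omega$ is $i$-high. For otherwise $|\nu|\ge|\omega'|$, and since $a\in\omega'$ we would have $\dist(\omega',\nu)\ge1000|\nu|$. Hence by \eqref{slope}
\beq\label{squarefn}
\sum_{\nu\in\mathcal W,\,\nu\subset\omega}\Lambda(\Xi_\nu;a,|\nu|)^2\lesssim\sum_{\nu\in\mathcal W,\,\nu\subset\omega}A^{2i}N_\nu\le V .
\endeq

A tile $s'$ that occurs in $\Xi_\omega$ but in none of these $\Xi_\nu$ satisfies $|a_{s'}-a|\lesssim\max(|\omega_s|,|\omega_{s'}|)$. If in addition $z\in s'^*$, then $s'$ is $K$-close to $s$, and so $s'=s$. By \eqref{admissible} and \eqref{trivial}, all these tiles together contribute $O(1)$ to $\Lambda(\Xi_\omega;a,|\omega|)$.

Using \eqref{slope}, we find a side of $a$ for which the sum $\Sigma$ of the $\Xi_\nu$ with $\nu\subset\omega$ has $\Lambda(\Sigma;a,|\omega|)\gtrsim A\sqrt V$. Up to $O(1)$ terms $\Xi_\nu$, this sum corresponds to a partial sum $\Phi_j$ with $2^j\le|\omega|$ that involves only intervals $\nu\subset\omega$. By \eqref{squarefn} and \eqref{slow}, for large $A$,
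$$\sum_{j'\le j}f_{j'}^*(x)^2\lesssim V,\qquad\|\Phi_j(x)\|\gtrsim A\sqrt V .$$

At least $k=\lceil n/2\rceil$ of the steps lead to the same side. Their values of $V$ lie in $[1,C\kappa^{-8}]$ and are separated by factors of at least $A^2$. Thus $x$ satisfies \eqref{event} with $B\sim A$ and with powers of two $V_1<\dots<V_k$. There are $O(\kappa^{-8})$ possible sequences $(V_i)$.

Take $q=10^5$ and fix $A$ so large that $C_qB^{-q}\le A^{-q/2}$. For fixed $s$ and $h$, Lemma \ref{deviation} and \eqref{nlarge} bound the measure of the set of these $x$ by
$$O(\kappa^{-8}A^{-qn/6}|I_s|)=O(\kappa^{10}|I_s|).$$
Integrate over $|h|\le K^2$ and sum over $s$ using \eqref{count}. We conclude that (I) holds only on a set of measure $O(\kappa^3|G|)$.\\

We exclude (II) by means of popularity and the Lipschitz condition. Let $0<\vartheta<1/2$, and put
$$d_i=(1-\vartheta)^i,\qquad r=\lceil2\vartheta^{-1}\log(1/\delta)\rceil .$$
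For a top $R$ define subsets of $J_R$ by
$$S_j=\{2^{j-1}\le\rho_{\ell_R}<2^{j+2}\},\qquad B_j=\{\rho_{\ell_R}<2^{j+2}\}.$$
A \emph{chain of length $p$} for $R$ at $x$ consists of integers $j_1<\dots<j_p$ with gaps at least $3$, integers $r\ge i_1\ge\dots\ge i_p\ge0$, and intervals $J_R\supset J_1\supset\dots\supset J_p\ni x$ from the grid of $J_R$, such that for each $l$
\beq\label{chain}
P_{J_l}(S_{j_l})>d_{i_l+1},\qquad P_J(B_{j_l})\le d_{i_l}\ \text{ for all grid intervals }J_l\subset J\subset J_R .
\endeq

\begin{lem}\label{rare}
If $r+1\le p/2$, then the set of $x$ at which $R$ has a chain of length $p$ has measure at most $(24\sqrt\vartheta)^p|J_R|$.
\end{lem}

\begin{proof}
Fix the sequence $(i_l)$, for which there are at most $2^{p+r}$ choices. Given a chain at $x$, put $J_0'=J_R$. Let $J_l'$ be the largest grid interval with $x\in J_l'\subset J_{l-1}'$ and $P_{J_l'}(S_{j_l})>d_{i_l+1}$. Inductively $J_l'\supset J_l$, so \eqref{chain} gives
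\beq\label{predictable}
P_{J_{l-1}'}(B_{j_l})\le d_{i_l}.
\endeq
Fix $j_1,\dots,j_{l-1}$ and $J_{l-1}'$. For each $j_l$ the possible intervals $J_l'$ are disjoint, and their total length is at most $|S_{j_l}\cap J_{l-1}'|/d_{i_l+1}$. The sets $S_{j_l}$ overlap at most three times, and by \eqref{predictable} their union has density at most $d_{i_l}$ in $J_{l-1}'$. So the total length of the $J_l'$, summed over $j_l$, is at most $6|J_{l-1}'|$.

Suppose that $l\ge2$ and $i_l=i_{l-1}$. Each $B_{j_l}$ contains $S_{j_{l-1}}$, which is disjoint from $S_{j_l}$ and has density more than $d_{i_l+1}$ in $J_{l-1}'$. The union of the $S_{j_l}$ then has density at most $d_{i_l}-d_{i_l+1}$, and the bound improves to $6\vartheta|J_{l-1}'|$. This happens for all but at most $r+1$ values of $l$. The measure in question is thus at most
$$2^{p+r}6^p\vartheta^{p-r-1}|J_R|\le(24\sqrt\vartheta)^p|J_R| .\qedhere$$
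\end{proof}

\begin{lem}\label{binary}
Assume $r+1\le n/100$. If {\rm(II)} holds at $z$, then there is a top $R$ with $z\in R^*$ that has a chain of length $\lceil n/8\rceil$ at $x$.
\end{lem}

\begin{proof}
For each word $w$ of length $n$ choose $s\in\A$ with $\omega_s\subset\omega_w$ and $z\in s^*$, and a top $R_w$ to which $s$ is subordinate. Then $z\in R_w^*$. Write $\ell_w$, $a_w$, $J_w$ and $\rho_w$ for the line, slope, grid interval and function $\rho$ of this top. Since $|\omega_w|\ge K^2/|I_s|$, subordination and popularity give
\beq\label{leaf}
|y-\ell_w(x)|\le2|\omega_w|,\qquad\dist(a_w,\omega_w)\le\frac{|\omega_w|}{10},\qquad P_{J_w}\Big(\rho_w\le\frac{|\omega_w|}{10}\Big)\ge\delta^2 .
\endeq
For the last bound note that $\rho_w(x')\le2/|I_{R_w}|$ whenever $(x',y')\in E(R_w)$.

Keep at least $2^n/3$ words $w$ whose intervals $J_w$ come from the same grid. For $k\ge0$ let $J(k)$ be the interval of this grid of length $2^{-k}$ containing $x$, and write $J_w=J(k_w)$. We call $k$ a time.

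For $|t-x|\le1$ let $a(t)$ be the unique solution of
$$a=u(t,y+a(t-x)).$$
It exists by \eqref{smalllip}. The same condition and \eqref{leaf} give
\beq\label{visible}
\big|\rho_w(t)-|a(t)-a_w|\big|\le10^{-3}\big(2|\omega_w|+|a(t)-a_w|\big).
\endeq
For every word $v$ put $D_k(v)=P_{J(k)}(a(t)\in11\omega_v)$. Then
$$D_k(v0)+D_k(v1)\le D_k(v),\qquad D_{k_w}(w)\ge\delta^2 .$$

We walk from the empty word to a kept word $w$, carrying a state $(i,k_+)$ that starts at $(0,\max k_w)$. At each word $v$ on the way we maintain
\beq\label{invariant}
k_w\le k_+,\qquad D_k(v)\le d_i\quad\text{for }k_w\le k\le k_+ .
\endeq
Let $v'$ be the child of $v$ that leads to $w$, and let $v''$ be the other child. For either child let $\tau$ be the last time $k\le k_+$ at which its value $D_k$ exceeds $d_{i+1}$, with $\tau=-\infty$ if there is none. We pass to $v'$ by one of three moves.
\begin{itemize}
\item A \emph{drop}, if $\tau(v')<k_w$. The new state is $(i+1,k_+)$.
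\item A \emph{switch}, if $k_w\le\tau(v')<\tau(v'')$. The new state is $(i,\tau(v'))$.
\item A \emph{free move}, if $k_w\le\tau(v')$ and $\tau(v'')<\tau(v')$. The state is unchanged.
\end{itemize}
The case $k_w\le\tau(v')=\tau(v'')$ is excluded by \eqref{invariant}, since $2d_{i+1}>d_i$. Each move preserves \eqref{invariant}. As $D_{k_w}(w)\ge\delta^2$, there are at most $r$ drops.

The times $\tau$ depend on $v$ and the state, but not on $w$. From a given word and state there are thus at most two drops, one switch and one free move. If $e(w)$ denotes the number of moves on the way to $w$ that are not free, it follows that
$$\sum_w6^{-e(w)}\le(1+3/6)^n .$$
Since there are at least $2^n/3$ kept words and $n$ is large, some $w$ has $e(w)\ge n/7$. The walk to this $w$ has at least $\lceil n/8\rceil$ switches.

Consider a switch at $v$ in the state $(i,k_+)$. Define $j$ by
$$2^j\le\dist(\omega_{v0},\omega_{v1})<2^{j+1}.$$
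By (II), \eqref{leaf} and \eqref{visible}, the sets $S_j$ and $B_j$ of the top $R_w$ satisfy
$$\{t\in J_w:a(t)\in11\omega_{v''}\}\subset S_j,\qquad B_j\subset\{t:a(t)\in11\omega_v\}.$$
So \eqref{chain} holds with the indices $j$ and $i$ and the interval $J(\tau(v''))$. List the switches from the last to the first. The indices $j$ then increase by at least $9$ each time, and the indices $i$ do not increase. The times $\tau(v'')$ increase, because every switch lowers $k_+$ below its own time $\tau(v'')$. Hence the switches form a chain.
\end{proof}

Choose $\vartheta$ with $24\sqrt\vartheta\le A^{-20000}$. We have $r\le200\epsilon\vartheta^{-1}\log(1/\kappa)+1$, while $n\ge\log(1/\kappa)/(250\log A)$ by \eqref{nlarge}. We can therefore fix $\epsilon$ so small that $r+1\le n/100$ for all small $\kappa$. By Lemmas \ref{rare} and \ref{binary}, together with \eqref{nlarge} and \eqref{tops}, the set where (II) holds has measure
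$$\lesssim K^2A^{-2500n}\sum_R|J_R|\lesssim K^2\kappa^{10}\delta^{-1}|G|\lesssim\kappa^3|G| .$$
This proves Proposition \ref{key}, and with it Theorem \ref{main}.

\end{document}
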